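\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title{Positive curvature and large cyclic symmetry on $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hsiang and Kleiner proved that a closed orientable positively curved four-manifold with an isometric circle action is homeomorphic to $S^4$ or $\CP^2$. We show that the circle cannot be replaced by a large cyclic group: for every $m$, there is a metric of positive sectional curvature on $S^2\times S^2$ with an effective isometric $\Z_m$-action. We also show that positive curvature cannot be replaced by almost-positive curvature, by constructing a circle-invariant example on the same manifold.
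\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the topology of positively curved manifolds has been proved under a symmetry assumption. The model is the theorem of Hsiang and Kleiner~\cite{HK}: a closed orientable four-manifold with positive sectional curvature and a nontrivial Killing field is homeomorphic to $S^4$ or $\CP^2$. Some such assumption is needed, since Brendle and Hung~\cite{BH} have recently constructed a positively curved metric on $S^2\times S^2$.

There are two natural ways to weaken the hypotheses of Hsiang and Kleiner. The first is to replace the circle by a finite group of large order, as in the work of Yang~\cite{Yang}, Hicks~\cite{Hicks} and Fang~\cite{Fang}. Fang proved that the conclusion survives for all large groups of odd order which are not cyclic, leaving open the cyclic case. The second is to assume only \emph{almost-positive curvature}, meaning that all planes are positively curved at an open dense set of points, or \emph{quasi-positive curvature}, meaning nonnegative curvature with one such point. To our knowledge, neither the cyclic case nor the almost-positive case has been decided.

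We show that the theorem fails in both cases. Let $M=S^2\times S^2\subset\R^3\times\R^3$, with points $(e,p)$, and fix a unit vector $k\in\R^3$. The stabilizer $O(2)\subset O(3)$ of $k$ acts diagonally on $M$, and it commutes with the free involution $\alpha(e,p)=(e,-p)$. For each unit vector $n\perp k$, the reflection in $n^\perp$ fixes the torus
$$T_n=\{(e,p)\in M\mid e\perp n,\ p\perp n\}.$$
Let $\cZ\subset\Gr_2(TM)$ be the compact set of tangent planes to these tori. Let $d(\sigma)$ be the distance from a plane $\sigma$ to $\cZ$, in any fixed Riemannian metric on $\Gr_2(TM)$.

\begin{definition}\label{D:mer}
A metric on $M$ is called \emph{meridional} if it has the following three properties:
\begin{enumerate}
\item[(i)] It is invariant under $O(2)$ and $\alpha$.
\item[(ii)] Every plane in $\cZ$ has zero curvature.
\item[(iii)] There is a $c>0$ such that $\sec(\sigma)\geq c\,d(\sigma)^2$ for all planes $\sigma$.
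\end{enumerate}
\end{definition}

Such a metric is positively curved at every point $(e,p)$ for which $e,p,k$ are linearly independent. Our first result therefore settles the almost-positive case.

\begin{theorem}\label{T:circle}
Meridional metrics exist. In particular, $S^2\times S^2$ admits a metric of almost-positive curvature with an effective isometric circle action.
\end{theorem}

By~\cite{HK}, the remaining flat tori cannot be removed while keeping the circle. Our main result is that they can be removed while keeping any one of its finite subgroups.

\begin{theorem}\label{T:Main}
For every integer $m\geq1$, $S^2\times S^2$ admits a metric of positive sectional curvature which is invariant under the cyclic group $\Z_m\subset SO(2)$ and under $\alpha$.
\end{theorem}

Thus the isometry groups of positively curved metrics on $S^2\times S^2$, which are all finite by~\cite{HK}, have unbounded order. Dividing by $\alpha$, we see that both theorems also hold for $S^2\times\RP^2$. Together with Fang's theorem, we obtain:

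\begin{cor}\label{C:odd}
A finite group of sufficiently large odd order acts effectively and isometrically on $S^2\times S^2$, for some metric of positive sectional curvature, if and only if it is cyclic.
\end{cor}

The construction has a precedent in the positive triples of Tapp~\cite{Tapp} and Kerr--Tapp~\cite{KT}. They consider bundles with positively curved base and fiber which are not fat, so that some planes mixing base and fiber directions are degenerate. Their criterion asks only that this degeneracy disappear to first order as one moves in a suitable direction. A loosely analogous derivative condition appears twice in our proofs. For Theorem~\ref{T:circle}, we move along the geodesics of the base of $M\to S^2$. For Theorem~\ref{T:Main}, we move along the circle orbits, and arrange that the shape of the flat tori changes to first order. The proofs do not use~\cite{BH} or any computer calculation. They give no lower bound on the pinching.

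In Section 2, we review earlier results and indicate what we borrow from them. In Section 3, we prove Theorem~\ref{T:circle}. In Sections 4 and 5, we deform an arbitrary meridional metric to prove Theorem~\ref{T:Main}.

\section{Previously known results}

We begin with circle actions. Grove and Wilking~\cite{GW} classified isometric circle actions on closed simply connected four-manifolds of nonnegative curvature up to equivariant diffeomorphism. Galaz-Garc\'ia~\cite{GG} showed that a closed simply connected four-manifold with quasi-positive curvature and an effective isometric $T^2$-action is diffeomorphic to $S^4$ or $\CP^2$. By Theorem~\ref{T:circle}, the rank of the torus in his result cannot be lowered. Kerin~\cite{Kerin} found almost-positive curvature on certain orbifold quotients of $S^3\times S^3$ by $T^2$, but his examples are not manifolds. In dimension five, Wilking~\cite{Wilking} found almost-positive curvature on $S^2\times S^3$.

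For finite groups, Yang~\cite{Yang} and Hicks~\cite{Hicks} obtained bounds on the Euler characteristic. The following result is needed only for Corollary~\ref{C:odd}.

\begin{theorem}\cite{Fang}\label{T:Fang}
There is a universal constant $C_0$ with the following property. If a closed oriented positively curved four-manifold admits an effective isometric action by a noncyclic group of odd order at least $C_0$, then it is homeomorphic to $S^4$ or $\CP^2$.
\end{theorem}

The positively curved metrics on $S^2\times S^2$ in~\cite{BH} and~\cite{CGS} are third-order perturbations of the nonnegatively curved metrics of Cheeger~\cite{Cheeger} and M\"uter~\cite{Muter}. We are not aware of a version of those constructions with a large isometry group.

Several of our tools have precedents. The expression $\cE$ of Section 3 extends the condition of Chaves--Derdzi\'nski--Rigas~\cite{CDR} for connection metrics. It is close to Tapp's condition for warped connection metrics~\cite{Tapp2}, and to Speran\c ca's formula for dual holonomy fields~\cite{Sp}. The idea of gaining curvature from a perturbation which rotates along short circles is due to Guo--Fang--Lu~\cite{GFL}, and was developed further by Ottenburger~\cite{Ott}. Both work with principal circle bundles over $S^2\times S^2$. Our circle acts on $S^2\times S^2$ itself, and the new difficulty is that all of the flat tori pass through its fixed points. Cheeger deformations along vector fields which are not Killing were used by Deng--Hu--Zhang~\cite{DHZ}.

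\section{A new example of almost-positive curvature}

In this section, we prove Theorem~\ref{T:circle}. For any metric $g$, we write $\kappa_g(X,Y)=g(R(X,Y)Y,X)$. The letters $c$ and $C$ denote positive constants which may change from line to line.

Let $E=S^2\times\R^3$ be the trivial bundle over the unit sphere, and let $\pi:P\to S^2$ be its bundle of oriented orthonormal frames. We identify $so(3)$ with $(\R^3,\times)$, and at each frame we identify $\R^3$ with the fiber of $E$. Let $D$ be a metric connection on $E$, with connection form $\theta$ on $P$. Its curvature is a section $\Omega$ of $E$: if $X\in T_eS^2$ is a unit vector and $n=e\times X$, then $R^D(X,n)V=\Omega\times V$.

A positive definite symmetric endomorphism $I$ of $E$ determines the $SO(3)$-invariant metric
$$g_P(X,Y)=\lb d\pi X,d\pi Y\rb+\lb I\theta(X),\theta(Y)\rb.$$
Let $U^*$ be the action field of $U\in\R^3$. For vectors $X,Y$ tangent to $P$, define $\mu(X),\Theta(X,Y)\in\R^3$ by
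$$\lb\mu(X),U\rb=g_P(X,U^*),\qquad \lb\Theta(X,Y),U\rb=g_P(\nabla_XU^*,Y).$$
Then $\Theta$ is skew-symmetric, and we set
$$\cK(X,Y)=\kappa_{g_P}(X,Y)+3\lb I^{-1}\Theta(X,Y),\Theta(X,Y)\rb.$$
Given a unit vector $X\in T_eS^2$ and $V\in E_e$, extend $V$ to be $D$-parallel along the great circle with initial velocity $X$. With primes denoting derivatives along this circle, define
$$u=\lb\Omega,V\rb,\qquad \cE(X,V)=u^2-(u')^2+2\lb I^{-1}V,V\rb''.$$

\begin{lem}\label{L:K}
Let $X$ be a horizontal unit vector, let $N$ be the horizontal lift of $n$, and let $Y=U^*+\beta N$. Put $V=IU$. Then
$$\Theta(X,Y)=\tfrac12(I'U+\beta I\Omega),\qquad \cK(X,Y)=\left(\beta-\tfrac12u'\right)^2+\tfrac14\cE(X,V).$$
\end{lem}

\begin{proof}
The horizontal geodesic with initial velocity $X$ is a parallel frame of $E$, in which we regard $I$ and $\Omega$ as functions of time. Along it, $\nabla_XN=\frac12[X,N]^{\rm vert}=-\frac12\Omega^*$. The expression $g_P(\nabla_XU^*,W^*)$ is symmetric in $U$ and $W$, because these fields are Killing and $[U^*,W^*]$ is vertical. Hence, with $H=\frac12I^{-1}I'$,
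$$\nabla_XU^*=(HU)^*+\tfrac12\lb IU,\Omega\rb N.$$
This gives the formula for $\Theta$. Differentiating again, at time zero we have
$$\nabla_X\nabla_XU^*=\big((H'+H^2)U-\tfrac14u\,\Omega\big)^*+\big(\tfrac34\lb I'U,\Omega\rb+\tfrac12u'\big)N.$$
This equals $-R(U^*,X)X$, since $U^*$ is a Jacobi field. We also have
\begin{gather*}
I(H'+H^2)=\tfrac12I''-\tfrac14I'I^{-1}I',\\
\tfrac12\lb I^{-1}V,V\rb''=-\tfrac12\lb I''U,U\rb+\lb I^{-1}I'U,I'U\rb.
\end{gather*}
Therefore
\begin{align*}
g_P(R(U^*,X)X,U^*)&=\tfrac14u^2+\tfrac12\lb I^{-1}V,V\rb''-\tfrac34\lb I^{-1}I'U,I'U\rb,\\
g_P(R(U^*,X)X,N)&=-\tfrac12u'-\tfrac34\lb I'U,\Omega\rb,\\
g_P(R(N,X)X,N)&=1-\tfrac34\lb I\Omega,\Omega\rb,
\end{align*}
the last by O'Neill's formula. Adding $3\lb I^{-1}\Theta,\Theta\rb$ to $\kappa_{g_P}(X,Y)$ cancels the terms with coefficient $\frac34$ and leaves
$$\tfrac14u^2+\tfrac12\lb I^{-1}V,V\rb''-\beta u'+\beta^2.\qedhere$$
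\end{proof}

No connection on $E$ is fat, since $u=0$ whenever $V\perp\Omega$. The last term of $\cE$ will supply positive curvature where $u=0$ but $u'\neq0$.

We now choose $D$ and $I$. Let $k^T=k-\lb k,e\rb e$, and for small $s>0$ define
\begin{gather*}
D_XV=\partial_XV+\omega(X)\times V,\qquad \omega(X)=-\tfrac12\,e\times X+s\lb k,e\times X\rb e,\\
\lb I^{-1}V,V\rb=|V|^2+\tfrac14\lb e,V\rb^2+\tfrac52s\lb e,V\rb\lb k^T,V\rb.
\end{gather*}
Both are invariant under the natural action of $O(2)$ on $E$. Along a great circle, write
$$V=v_1e+v_2X+v_3n,\qquad k=k_1e+k_2X+Ln.$$
Here $k_1'=k_2$ and $k_2'=-k_1$. The number $L$ is constant, and it vanishes exactly when the circle passes through $k$.

\begin{lem}\label{L:E}
For every sufficiently small $s>0$, there are constants $c,C>0$ such that
$$\cE(X,V)\geq c\,(v_1^2+v_2^2+L^2v_3^2),\qquad |u'|\leq C(|v_1|+|v_2|+|Lv_3|).$$
Moreover, $\cE(X,n)=0$ when $L=0$.
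\end{lem}

\begin{proof}
We have $\omega(X)=-\frac12n+sLe$ and $\omega(n)=\frac12X-sk_2e$, so
\begin{align*}
\Omega=d\omega(X,n)+\omega(X)\times\omega(n)
&=\big(-e+2sk_1e-sk^T\big)+\big(\tfrac14e+\tfrac12sk^T\big)\\
&=-\big(\tfrac34-2sk_1\big)e-\tfrac12sk^T.
\end{align*}
For a parallel field $V$,
$$v_1'=\tfrac12v_2,\qquad v_2'=-\tfrac12v_1+sLv_3,\qquad v_3'=-sLv_2.$$
In terms of $l=sLv_3$, these equations give the closed system
$$v_1'=\tfrac12v_2,\qquad v_2'=-\tfrac12v_1+l,\qquad l'=-s^2L^2v_2.$$
Since $|V|$ is constant,
\begin{align*}
-u&=\tfrac34v_1+\tfrac12l+s\big(\tfrac12k_2v_2-2k_1v_1\big),\\
2\lb I^{-1}V,V\rb''&=\big(\tfrac12v_1^2+5v_1l+5sk_2v_1v_2\big)''.
\end{align*}
Thus $u'$ is a linear form and $\cE$ is a quadratic form in $(v_1,v_2,l)$, with coefficients which are polynomials in $s,k_1,k_2,L$. Setting $s=0$ in the coefficients of $\cE$ gives
$$\big(\tfrac34v_1+\tfrac12l\big)^2-\tfrac9{64}v_2^2+\tfrac14v_2^2+(v_1+5l)\big(\tfrac12l-\tfrac14v_1\big)
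=\tfrac5{16}v_1^2+\tfrac7{64}v_2^2+\tfrac{11}4l^2.$$
This form is positive definite, and $k_1,k_2,L$ are bounded. So $\cE$ is uniformly positive definite in $(v_1,v_2,l)$ for small $s$, and all of the claims follow.
\end{proof}

Fix such an $s$, small enough that $I$ is positive definite. Let $S^2_r$ be the unit sphere with its metric multiplied by $r^2$. Let $g_r$ be the quotient metric on
$$M=(P\times S^2_r)/SO(3),$$
the unit sphere bundle of $E$. An element $\varrho\in O(2)$ acts isometrically on $P\times S^2_r$ by sending $(e,a,p)$ to $(\varrho e,(\det\varrho)\varrho a,(\det\varrho)p)$, where $a$ is a frame. This induces the diagonal action on $M$. The antipodal map of $S^2_r$ induces $\alpha$. So $g_r$ has property (i) of Definition~\ref{D:mer}.

\begin{proof}[Proof of Theorem~\ref{T:circle}]
We show that $g_r$ is meridional for small $r$. The vertical fields of $P\times S_r^2\to M$ are $(U^*,-U\times p)$, and their Gram matrix is $I_r=I+r^2(1-pp^T)$. The horizontal vectors are
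$$(X,\,r^{-2}\mu(X)\times p),\qquad \mu(X)\perp p.$$
Let $\cG$ be the space of $SO(3)$-orbits of triples $(a,p,\sigma)$, where $\sigma\subset T_aP$ is a plane with $\mu(\sigma)\perp p$. For each $r$, the above description identifies $\cG$ equivariantly with $\Gr_2(TM)$. We evaluate all quantities on a $g_P$-orthonormal basis $X,Y$ of $\sigma$, and we put $B=\mu(X)\times\mu(Y)$. By O'Neill's formula, the curvature $\kappa_r$ of the corresponding pair of vectors in $M$ is
\begin{equation}\label{E:ON}
\kappa_r=\kappa_{g_P}+r^{-6}|B|^2+3\big\lb I_r^{-1}(\Theta-r^{-2}B),\Theta-r^{-2}B\big\rb.
\end{equation}
We have $I_r^{-1}\geq(1-Cr^2)I^{-1}$. Also, $|x-y|^2\geq(1-r)|x|^2-r^{-1}|y|^2$ in any inner product space. So for small $r$,
\begin{equation}\label{E:low}
\kappa_r\geq\cK-Cr|\Theta|^2+\tfrac12r^{-6}|B|^2.
\end{equation}

Let $\cZ_0\subset\cG$ consist of the triples for which $\sigma$ is spanned by $n^*$ and a horizontal $X$ with $L=0$, and $p\perp n$. When $L=0$, the vector $n$ is parallel and $In=n$. It follows that $\cZ_0$ corresponds to $\cZ$ for every $r$. By Lemmas~\ref{L:K} and~\ref{L:E}, the quantities $\Theta$, $B$ and $\cK$ vanish on $\cZ_0$. So~\eqref{E:ON} gives property (ii). Writing $d_0$ for the distance to $\cZ_0$ in $\cG$, we also have $|\Theta|\leq Cd_0$. In view of~\eqref{E:low}, property (iii) will hold for small $r$ once we find a $\Lambda$ with
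\begin{equation}\label{E:claim}
\cK+\Lambda|B|^2\geq c\,d_0^2\quad\text{on }\cG.
\end{equation}

First suppose that $B=0$. Then $\sigma$ has a basis as in Lemma~\ref{L:K}. Since $\beta^2+|V|^2$ is bounded away from zero, the two lemmas give
$$\cK\geq c(\beta^2+v_1^2+v_2^2+L^2v_3^2)\geq c(\beta^2+v_1^2+v_2^2+L^2).$$
When the right side is small, we can reach $\cZ_0$ in three steps. We rotate $(e,X,n)$ to make $n\perp k$, replace $Y$ by $\pm n^*$, and move $p$, which is orthogonal to $V$, into $n^\perp$. The total displacement is at most $C(|\beta|+|v_1|+|v_2|+|L|)$. Thus $\cK\geq c\,d_0^2$ on $\{B=0\}$.

Next, observe that the differential of $\cK$ vanishes on $\cZ_0$. Indeed, $\cK$ is invariant under the reflection in $n^\perp$. Near a tangent plane of $T_n$, the fixed set of this reflection in $\cG$ consists of the tangent planes of $T_n$, and $\cK$ is zero on these.

Now let $\sigma$ be close to $\cZ_0$. Choose its basis so that $\mu(X)\perp\mu(Y)$ and $|\mu(X)|\leq|\mu(Y)|$. Then $|\mu(Y)|\geq c$, so $|\mu(X)|\leq C|B|$. Replacing $X$ by its horizontal part yields a point $\bar\sigma$ of $\{B=0\}$ within distance $C|B|$ of $\sigma$. Hence
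$$\cK(\sigma)\geq c\,d_0(\bar\sigma)^2-C\big(d_0(\bar\sigma)+|B|\big)|B|\geq c\,d_0(\sigma)^2-C|B|^2.$$
This proves~\eqref{E:claim} on a neighborhood of $\cZ_0$. On the compact complement of this neighborhood, $\cK>0$ wherever $B=0$, so~\eqref{E:claim} holds there as well for large $\Lambda$.
\end{proof}

\section{Preliminary results}

This section contains three lemmas needed for Theorem~\ref{T:Main}. The first concerns a Cheeger deformation along a vector field which need not be Killing. For a symmetric $2$-tensor $\Sigma$, write
\begin{gather*}
\det\nolimits_\Sigma(X_1,X_2)=\Sigma(X_1,X_1)\Sigma(X_2,X_2)-\Sigma(X_1,X_2)^2,\\
d^\nabla\Sigma(X_1,X_2,X_0)=(\nabla_{X_1}\Sigma)(X_2,X_0)-(\nabla_{X_2}\Sigma)(X_1,X_0).
\end{gather*}

\begin{lem}\label{L:Cheeger}
Let $W$ be a vector field on a closed Riemannian manifold $(M,g)$, let $\Sigma=\cL_Wg$, and let $b>0$. Define $\hat g$ by $\hat g^{-1}=g^{-1}+b\,W\otimes W$. Given tangent vectors $X_1,X_2$, put
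$$a_i=g(X_i,W),\qquad \hat X_i=X_i+ba_iW,\qquad X_0=a_1X_2-a_2X_1.$$
Then
\begin{align*}
\kappa_{\hat g}(\hat X_1,\hat X_2)\geq{}&\kappa_g(X_1,X_2)-\tfrac b4\det\nolimits_\Sigma(X_1,X_2)\\
&-b\,|d^\nabla\Sigma(X_1,X_2,X_0)|-\tfrac{b^2}2|(\cL_W\Sigma)(X_0,X_0)|.
\end{align*}
\end{lem}

\begin{proof}
Let $\Phi_\tau$ be the flow of $W$, and give $M\times\R$ the metric $\Phi_\tau^*g+b^{-1}d\tau^2$. The field $\partial_\tau-W$ is Killing, and $(x,\tau)\mapsto\Phi_\tau(x)$ is a Riemannian submersion onto $(M,\hat g)$. Along $\tau=0$, the horizontal lift of $\hat X_i$ is $X_i+\sqrt b\,a_i\nu$, where $\nu=\sqrt b\,\partial_\tau$ is the unit normal. The wedge product of the two lifts is $X_1\wedge X_2+\sqrt b\,\nu\wedge X_0$.

The slice $\tau=0$ has second fundamental form $\pm\frac12\sqrt b\,\Sigma$. By the Gauss, Codazzi and Riccati equations, the curvature of the two lifts is
\begin{align*}
&\kappa_g(X_1,X_2)-\tfrac b4\det\nolimits_\Sigma(X_1,X_2)\pm b\,d^\nabla\Sigma(X_1,X_2,X_0)\\
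&\qquad+b^2\big(\tfrac14|\Sigma(X_0,\cdot)|^2-\tfrac12(\cL_W\Sigma)(X_0,X_0)\big).
\end{align*}
The lemma follows from O'Neill's formula.
\end{proof}

From now on, $g$ is a meridional metric. Let $R_\psi\in SO(2)$ be the rotation through the angle $\psi$, and let $J$ be the corresponding Killing field. Fix one of the tori $T=T_n$, so that the others are $T^\psi=R_\psi T$. Each is the fixed set of an isometric reflection which reverses $J$. So each is totally geodesic and orthogonal to $J$, and each is flat by property (ii).

All of the tori pass through the four fixed points $(\pm k,\pm k)$ of the circle action, and distinct tori meet only there. Let $T_\circ$ be $T$ with these points removed. The union of the sets $R_\psi T_\circ$ is the smooth hypersurface
$$\cN=\{(e,p)\mid\det(e,p,k)=0\}\setminus\{(\pm k,\pm k)\}.$$
The map $(w,\psi)\mapsto R_\psi w$ identifies $\cN$ with the quotient of $T_\circ\times\R/2\pi\Z$ by $(w,\psi)\sim(R_\pi w,\psi+\pi)$. On the flat torus $T$, the isometry $R_\pi$ is a point reflection and $\alpha$ is a translation. So both preserve every parallel symmetric $2$-tensor on $T$.

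Let $t$ be the distance in $M$ to the set of fixed points. Choose $\rho>0$ so that the balls of radius $3\rho$ about these points are disjoint normal coordinate balls. Each ball meets $T$ in a Euclidean disk, with a linear coordinate $w$ such that $t=|w|$.

Let $\gamma$ be a parallel symmetric $2$-tensor on $T$, which we also regard as a matrix. Let $\chi(t)$ be a smooth function which equals $1$ near $t=0$ and vanishes for $t\geq\rho$. Define a vector field and a tensor on $T$ by
$$\xi(\gamma,\chi)=\tfrac12\chi(t)\,\gamma w,\qquad \gamma^\chi=\gamma-\cL_{\xi(\gamma,\chi)}(g|_T),$$
where $\xi(\gamma,\chi)$ is zero outside the four disks. Both are invariant under $R_\pi$ and $\alpha$. The tensor $\gamma^\chi$ vanishes near the fixed points, and it equals $\gamma$ off the support of $\chi$.

\begin{lem}\label{L:cut}
For small $\delta>0$, there is such a function $\chi_\delta$, supported in $\{t\leq e^{-1/\delta}\}$, with the following property. For every parallel $\gamma$ with $|\gamma|\leq 4$,
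$$|\xi(\gamma,\chi_\delta)|\leq C,\qquad |\gamma^{\chi_\delta}|\leq C,\qquad |\nabla\gamma^{\chi_\delta}|\leq C\,\frac\delta t\,\mathbf 1_{[e^{-2/\delta},\,e^{-1/\delta}]}(t),$$
where $C$ is independent of $\delta$.
\end{lem}

\begin{proof}
Fix a smooth function $\lambda:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $\chi_\delta(t)=\lambda(-\delta\log t)$. Its derivatives are supported in $[e^{-2/\delta},e^{-1/\delta}]$, and $t|\chi_\delta'|+t^2|\chi_\delta''|\leq C\delta$. The estimates follow because $\gamma^{\chi_\delta}$ is the sum of $(1-\chi_\delta)\gamma$ and the symmetric part of $-d\chi_\delta\otimes\gamma w$.
\end{proof}

\begin{lem}\label{L:conf}
There is a constant $\delta_0>0$ with the following property. Let $f(t)\geq0$ be smooth, constant near $0$, and supported in $[0,\rho]$, with $\int tf(t)\,dt\leq\delta_0$. Then there is a smooth function $\varphi$ on $M$, invariant under $O(2)$ and $\alpha$, such that $-\Delta(\varphi|_T)\geq f(t)-1$ on $T$.
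\end{lem}

\begin{proof}
Fix a smooth function $\lambda(t)$ which is $1$ on $[0,\rho]$ and $0$ for $t\geq2\rho$. Define $\varphi=\varphi(t)$ to vanish for $t\geq2\rho$ and to satisfy
$$t\varphi'(t)=-\lambda(t)\int_0^tyf(y)\,dy.$$
Near the fixed points, $\varphi$ is an affine function of $t^2$, so it is smooth on $M$. On $T$,
$$-\Delta\varphi=f(t)+\frac{\lambda'(t)}t\int_0^tyf(y)\,dy\geq f(t)-C\delta_0.\qedhere$$
\end{proof}

\section{The deformation to positive curvature}

In this section, we prove Theorem~\ref{T:Main}. Fix $m$, and let $\Gamma=\Z_m\times\lb\alpha\rb$. In a parallel orthonormal frame on $T$, define
$$\gamma(\psi)=\frac1m\begin{pmatrix}\cos2m\psi&\sin2m\psi\\ \sin2m\psi&-\cos2m\psi\end{pmatrix},\qquad \dot\gamma=\frac{d\gamma}{d\psi}.$$
This family has period $\pi/m$. Its essential property is that $\det\dot\gamma(\psi)=-4$ for every $\psi$.

Fix a cutoff function $\chi$ as in Section 4, and let $\delta>0$ be small. We choose a symmetric $2$-tensor $h$, independent of $\delta$, and a vector field $\eta$ on $M$ such that, for all $\psi$,
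$$(R_\psi^*h)|_T=\gamma(\psi)^\chi,\qquad R_\psi^*\eta=\xi(\dot\gamma(\psi),\chi)-\xi(\dot\gamma(\psi),\chi_\delta)\ \text{ along }T.$$
The right sides respect the identification $(w,\psi)\sim(R_\pi w,\psi+\pi)$ and vanish near the fixed points. So they define smooth, compactly supported data on $\cN$, which extend smoothly to $M$. These data are $\Gamma$-invariant, so after averaging we may assume that $h$ and $\eta$ are $\Gamma$-invariant.

Put
$$g_\eps=g+\eps h,\qquad W_\eps=J+\eps\eta,\qquad \hat g_\eps^{-1}=g_\eps^{-1}+b\,W_\eps\otimes W_\eps,$$
where $b\geq1$ will be chosen below. Since $J$ is Killing for $g$,
$$\cL_{W_\eps}g_\eps=\eps S+O(\eps^2),\qquad S=\cL_Jh+\cL_\eta g.$$
By the choice of $\eta$, the restriction of $S$ to $T^\psi$ is
\begin{equation}\label{E:S}
S^\psi:=(R_\psi^*S)|_T=\dot\gamma(\psi)^{\chi_\delta}.
\end{equation}
Thus $S^\psi$ is parallel, with determinant $-4$, outside four very small disks.

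In what follows, $c$ is the constant of Definition~\ref{D:mer}. Constants $C$ may depend on $g$ and $h$, but not on $b$, $\delta$ or $\eps$. The constants implicit in $O(\cdot)$ may also depend on $b$, $\delta$ and the function $\varphi$ chosen later. Given a plane $\sigma$, let $X_1,X_2$ be a $g$-orthonormal basis of it, and write $d=d(\sigma)$. Choose a plane $\sigma_0\in\cZ$ at distance $d$ from $\sigma$, and say that $\sigma_0$ is tangent to $T^\psi$ at $R_\psi w$. We write $t$ for $t(w)$.

\begin{lem}\label{L:first}
There is a constant $C_1\geq0$, depending only on $g$ and $h$, such that for small $|\eps|$,
$$\kappa_{g_\eps}(X_1,X_2)\geq\tfrac c2d^2-C_1\eps^2.$$
\end{lem}

\begin{proof}
The metric induced by $g_\eps$ on $T^\psi$ corresponds to
$$g|_T+\eps\gamma(\psi)-\eps\cL_{\xi(\gamma(\psi),\chi)}(g|_T).$$
To first order in $\eps$, this is the pullback of the flat metric $g|_T+\eps\gamma(\psi)$ by a diffeomorphism. So its Gauss curvature is at most $C\eps^2$ in absolute value. The second fundamental form of $T^\psi$ is at most $C|\eps|$. By the Gauss equation, $\partial_\eps\kappa_{g_\eps}|_{\eps=0}$ vanishes on $\cZ$, and it is therefore bounded by $Cd$. Hence $\kappa_{g_\eps}(X_1,X_2)\geq cd^2-C|\eps|d-C\eps^2$.
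\end{proof}

Let $\hat X_i$ be the vectors given by Lemma~\ref{L:Cheeger} for $g_\eps$ and $W_\eps$.

\begin{lem}\label{L:second}
For small $|\eps|$,
$$\kappa_{\hat g_\eps}(\hat X_1,\hat X_2)\geq\tfrac c4d^2+\eps^2\big(b-C_1-f_\delta(t)\big)-O\big(|\eps|(d+|\eps|)^2\big),$$
where
$$f_\delta(t)=C\Big(b\,\mathbf 1_{[0,\,e^{-1/\delta}]}(t)+\frac{b^2\delta^2}{t^2}\,\mathbf 1_{[e^{-2/\delta},\,e^{-1/\delta}]}(t)\Big).$$
\end{lem}

\begin{proof}
We estimate the four terms of Lemma~\ref{L:Cheeger}, with $\Sigma=\cL_{W_\eps}g_\eps$. The first is covered by Lemma~\ref{L:first}. Let $\mathbf 1$ stand for $\mathbf 1_{[0,\,e^{-1/\delta}]}(t)$. By~\eqref{E:S} and Lemma~\ref{L:cut}, the second term satisfies
\begin{align*}
-\tfrac b4\det\nolimits_\Sigma(X_1,X_2)&=-\tfrac b4\eps^2\det S^\psi(w)+O\big(\eps^2(d+|\eps|)\big)\\
&\geq\eps^2(b-Cb\mathbf 1)-O\big(\eps^2(d+|\eps|)\big).
\end{align*}

The planes in $\cZ$ are orthogonal to $J$, so $|g(X_i,J)|\leq Cd$. Also, $|\eta|\leq C$ along the tori, by Lemma~\ref{L:cut}. Therefore
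$$|a_i|=|g_\eps(X_i,W_\eps)|\leq C(d+|\eps|)+O\big(|\eps|(d+|\eps|)\big).$$
Since $\cL_{W_\eps}\Sigma=O(|\eps|)$, the fourth term is $O(|\eps|(d+|\eps|)^2)$.

Because $T^\psi$ is totally geodesic, the components of $\nabla S$ tangent to it are those of $\nabla S^\psi$. So for $j=1,2$,
$$|d^\nabla\Sigma(X_1,X_2,X_j)|\leq C|\eps|\,|\nabla S^\psi(w)|+O\big(|\eps|(d+|\eps|)\big).$$
Up to an error $O(|\eps|(d+|\eps|)^2)$, the size of the third term is thus at most
$$Cb|\eps|\,|\nabla S^\psi(w)|\,(d+|\eps|)\leq\tfrac c4d^2+C\eps^2\big(b^2|\nabla S^\psi(w)|^2+\mathbf 1\big).$$
The gradient estimate of Lemma~\ref{L:cut} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Let $g$ be a meridional metric, as provided by Theorem~\ref{T:circle}. With $h$ as above, set $b=C_1+3$. We have
$$\int_0^\infty tf_\delta(t)\,dt\leq C\big(be^{-2/\delta}+b^2\delta\big),$$
which tends to $0$ with $\delta$. So we can fix $\delta$ small enough that $f_\delta\leq f$ for some function $f$ satisfying the hypotheses of Lemma~\ref{L:conf}. Let $\varphi$ be the function given by that lemma, and define
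$$\tilde g_\eps=e^{2\eps^2\varphi}\,\hat g_\eps.$$
This metric is $\Gamma$-invariant, because $g$, $h$, $J$, $\eta$ and $\varphi$ are.

The metric $\hat g_0$ is $O(2)$-invariant, so the tori are totally geodesic for it. Since they are orthogonal to $J$, it induces the same metric on them as $g$ does, and $\hat X_i=X_i$ when $\eps=0$ and $\sigma\in\cZ$. In that case, the trace of the $\hat g_0$-Hessian of $\varphi$ over $\sigma$ equals $\Delta(\varphi|_T)(w)$. The formula for a conformal change therefore gives, for every $\sigma$,
$$e^{-2\eps^2\varphi}\kappa_{\tilde g_\eps}(\hat X_1,\hat X_2)=\kappa_{\hat g_\eps}(\hat X_1,\hat X_2)-\eps^2\Delta(\varphi|_T)(w)+O\big(\eps^2(d+|\eps|)\big).$$
By Lemmas~\ref{L:second} and~\ref{L:conf}, the right side is at least
$$\tfrac c4d^2+2\eps^2-O\big(|\eps|(d+|\eps|)^2\big).$$
The error term is uniform in $\sigma$, and $(d+|\eps|)^2\leq2(d^2+\eps^2)$. So this expression is positive for all $\sigma$ once $\eps\neq0$ is sufficiently small. The map $X\mapsto\hat X$ is an automorphism of $TM$, so every plane is spanned by such a pair $\hat X_1,\hat X_2$. Thus $\tilde g_\eps$ has positive sectional curvature.
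\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:odd}]
Cyclic groups occur by Theorem~\ref{T:Main}. Noncyclic groups of odd order at least $C_0$ are excluded by Theorem~\ref{T:Fang}.
\end{proof}

\end{document}
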